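\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{proposition}{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\mes}{mes}

\begin{document}

\title[Schr\"odinger operators over the standard map]{On positivity at all energies and localization for Schr\"odinger operators over the standard map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the standard map with a large parameter, we bound the mean Lyapounov exponent of the associated Schr\"odinger operators from below at every energy, and we prove Anderson localization for a set of phases of nearly full area. This covers all non-constant H\"older sampling functions outside an explicit class of infinite codimension, as well as the linearization of the map itself. The statements on means and areas use a recent entropy bound of Slijep\v cevi\'c.
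\end{abstract}

\maketitle

\section{Definitions}

(1.1) Throughout, $\lambda$ is large and
$$T(x,y)=(2x-y+\lambda\sin2\pi x,\;x)$$
is the standard map of $\T^2$. It preserves Lebesgue measure. We write $T^nz=(x_n,x_{n-1})$ and
$$\chi(z)=\lim_{n\to\infty}\tfrac1n\log\|DT^n(z)\|,\qquad \Omega_\ve=\{z:\chi(z)\ge(1-\ve)\log\lambda\},$$
$$\Lambda=20\lambda,\qquad\mu=\lambda^{9/10},\qquad d(z)=\frac{\log\Lambda-\chi(z)}{\log\lambda}.$$
Since $\|DT\|\le7\lambda$, we have $1/\log\lambda\le d\le2$. Also $d\le2\ve$ on $\Omega_\ve$ if $\lambda>\lambda_0(\ve)$.

(1.2) For a continuous $\vp:\T^2\to\R$, let
$$(H_zu)_n=u_{n+1}+u_{n-1}+\vp(T^nz)u_n$$
on $\ell^2(\Z)$, and let $H_z^+$ be its restriction to $n\ge1$ with $u_0=0$. Put
$$A(x,y)=\begin{pmatrix}E-\vp(x,y)&-1\\1&0\end{pmatrix},\qquad M_{a,b}(E,z)=A(T^bz)\cdots A(T^{a+1}z),$$
$$L(E,z)=\lim_{N\to\infty}\tfrac1N\log\|M_{0,N}(E,z)\|,\qquad L(E)=\int_{\T^2}L(E,z)\,dz .$$
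Thus $L(E)$ is the mean Lyapounov exponent. An operator is \emph{localized} if it has pure point spectrum with exponentially decaying eigenfunctions.

(1.3) We consider two kinds of sampling functions.
\begin{itemize}
\item[(H)] $\vp$ is non-constant, H\"older of some exponent $\alpha>0$, and independent of $\lambda$.
\item[(A)] $\vp(x,y)=g\,v(x)$, where $v$ is a fixed non-constant real analytic function on $\T$ and $1\le g\le\exp(\lambda^{1/4})$.
\end{itemize}
The \emph{linearized operator} is the case $v=-\cos2\pi x$, $g=2\pi\lambda$ of (A). For it, $A=DT$ at $E=2$.

(1.4) In case (H), let $\gamma(E)$ be the Lyapounov exponent of $A(\xi_n,\xi_{n-1})\cdots A(\xi_1,\xi_0)$, where the $\xi_n$ are independent and uniform on $\T$. Call $E$ \emph{exceptional} if
$$\vp(x,y)=E-m(x)-\frac1{m(y)}$$
for some continuous $m:\T\to\R\setminus\{0\}$, and \emph{critical} if moreover $\int\log|m|=0$. There is no exceptional energy if $\vp$ depends on one variable only, or if $\vp$ is not of the form $\vp_1(x)+\vp_2(y)$.

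Our results are Propositions 1--3 in \S8.

\section{Known results}

(2.1) Bourgain \cite{B} proved that $L(E)>0$ for almost every $E$ when $\vp\in C^1$ is non-constant and $\lambda$ is large. His argument gives no lower bound and says nothing about a prescribed energy. Shamis and Spencer \cite{SS} showed that, for the linearized operator, $L(E)$ is of order $\log\lambda$ outside a set of energies of exponentially small measure.

(2.2) The preprint \cite{O} proves that $T$ has positive metric entropy for all large $\lambda$. Building on it, the preprint \cite{Sl} of Slijep\v cevi\'c proves that the entropy is at least $\log(2\pi\lambda+4)-2^{430}$ for $\lambda\ge\exp(2^{50000})$. By Pesin's formula the entropy is $\int\chi$, so these are statements about the linearized operator at the single energy $E=2$. From \cite{Sl} and Chebyshev's inequality,
$$\int_{\T^2}d(z)\,dz\le\frac C{\log\lambda},\qquad\mes(\T^2\setminus\Omega_\ve)\le\frac C{\ve\log\lambda}.$$
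These bounds are used only in \S8.

(2.3) Let $(X_n)$ be a stationary Markov chain and $A$ a bounded measurable $SL_2(\R)$-valued function of its state. If $A(X_n)\cdots A(X_0)$ has exponent zero, there is a measurable family $\pi_X$ of probability measures on $\PP$ with $A(X_0)\pi_{X_0}=\pi_{X_1}$ almost surely. (This is Furstenberg's criterion as extended by Virtser, Royer and Guivarc'h; see \cite{L}.)

(2.4) For spectrally almost every $E$, the equation $H_zu=Eu$ has a non-zero solution with $|u_k|\le C(1+|k|)$. The same holds for $H_z^+$ (Shnol--Berezanskii; see \cite{K}).

(2.5) For expanding or uniformly hyperbolic base maps, positivity and localization are studied in \cite{BS,Bj,ADZ}. Those results do not apply to $T$, which may have elliptic islands \cite{D}. We do borrow several ideas. The treatment of stationary measures in \S3 follows Furstenberg and Kifer \cite{FK}. Hyperbolic times come from Pliss and Alves (see \cite{A}), and are used for the standard map in \cite{O,Sl}. Combining martingale deviation bounds with an elimination of the energy is the scheme of Bourgain and Schlag \cite{BS}. In \S7 we run it at linear scales and count components of sets of energies, as Jitomirskaya and Zhu \cite{JZ} do.

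\section{The random model}

Assume (H). Let $R(x,y)=(y,x)$ and $\vp^*=\vp\circ R$. Reversing the order of a product of Schr\"odinger matrices does not change its norm, so $\vp$ and $\vp^*$ have the same $\gamma$. They also have the same exceptional energies, with $m^*=1/m$. We identify $\PP$ with $\R\cup\{\infty\}$ through $(u_1,u_2)\mapsto u_1/u_2$.

(3.1) \emph{There is at most one exceptional energy. Its function $m$ is unique, and $\gamma=|\int\log|m||$ there.}

\textbf{Proof.} Given two representations $(E_1,m_1)$ and $(E_2,m_2)$, separation of variables shows that $c=m_1-m_2$ and $c'=1/m_1-1/m_2$ are constants. Then $c'm_1(m_1-c)=-c$. Since $m_1$ takes infinitely many values, $c=c'=0$, and so $E_1=E_2$. Finally $A(x,y)\binom{m(y)}1=m(y)\binom{m(x)}1$, so the cocycle is continuously conjugate to a triangular one with diagonal entries $m(y)^{\pm1}$. \qed

(3.2) \emph{Let $\pi_x$ be a measurable family of probability measures on $\PP$ with $A(x,y)\pi_y=\pi_x$ for a.e.\ $(x,y)$. Then $E$ is exceptional. If the $\pi_x$ are point masses, then $\pi_x=\delta_{m(x)}$ a.e.}

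\textbf{Proof.} Write $\iota(w)=-1/w$ and $\tau_s(w)=w+s$, so that $A$ acts as $\tau_{E-\vp}\,\iota$. We have $\pi_x\{\infty\}=\pi_y\{0\}$ a.e., so both sides equal one constant, which is at most $1/2$. Let $p(x)$ and $q(y)$ be the smallest medians of the normalized restrictions of $\pi_x$ and $\iota\pi_y$ to $\R$. Then
$$E-\vp(x,y)=p(x)-q(y)\quad\text{a.e.}$$
After a change on null sets, $p$ and $q$ are continuous and this holds everywhere. Next, $\tau_{-p(x)}\pi_x=\tau_{-q(y)}\iota\pi_y$ a.e., so both sides equal a fixed measure. This measure is preserved by $F_y=\tau_{-q(y)}\,\iota\,\tau_{p(y)}$ for a.e.\ $y$, hence for all $y$.

The stabilizer in $PSL_2(\R)$ of a probability measure on $\PP$ fixes a point of the upper half-plane, or preserves a set of one or two points of $\PP$. As $\T$ is connected, either all $F_y$ exchange two points $w_0,w_1\in\PP$, or all $F_y$ fix one point $w$.

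In the first case the trace $p(y)-q(y)$ of $F_y$ vanishes. Then $(w_0+p)(w_1+p)=-1$ if both points are finite, and $p=-w_1$ if $w_0=\infty$. Hence $p=q$ is constant, contrary to (H).

In the second case $w\ne\infty$ and $w+q=-1/(w+p)$. If $\operatorname{Im}w>0$, taking imaginary parts gives $|w+p|=1$, and again $p,q$ are constant. So $w$ is real, and $E$ is exceptional with $m=w+p$.

For point masses, $\pi_x=\delta_{p(x)}$ and $q=-1/p$, so $p=m$ by (3.1). \qed

Call $E$ \emph{admissible} unless it is exceptional with $\int\log|m|<0$. For at least one of $\vp,\vp^*$, every energy is admissible.

(3.3) \emph{Let $\cE$ be a compact set of admissible energies and $\delta>0$. There is a uniformly bounded, equicontinuous family $(\Psi_E)_{E\in\cE}$ of functions on $\T\times\PP$ such that}
$$\Phi_E(x,y,u)=\log\frac{\|A(x,y)u\|}{\|u\|}-\gamma(E)+\Psi_E(x,A(x,y)u)-\Psi_E(y,u)$$
\emph{satisfies $|\int\Phi_E(x,y,u)\,dx|\le\delta$ for all $y,u$. Moreover $\gamma$ is continuous on $\cE$.}

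\textbf{Proof.} Let
$$P\Psi(y,u)=\int\Psi(x,A(x,y)u)\,dx,\qquad f(y,u)=\int\log\frac{\|A(x,y)u\|}{\|u\|}\,dx .$$
A $P$-stationary probability measure has the form $\nu=\nu_y(du)\,dy$ with $\nu_x=\int A(x,y)\nu_y\,dy$. We claim that $\int f\,d\nu=\gamma(E)$.

We may take $\nu$ ergodic. For $\nu$-a.e.\ $(y,u)$, the random product started at $\xi_0=y$ then expands $u$ at the rate $\int f\,d\nu$ almost surely. Suppose this rate is not $\gamma$. By Oseledets' theorem it equals $-\gamma<0$, and $u$ is the contracting direction of $(y,\xi_1,\xi_2,\dots)$. By Fubini, $\nu_y$ is then a point mass, and stationarity forces $A(x,y)\nu_y=\nu_x$ a.e. By (3.2), $\nu_y=\delta_{m(y)}$. Hence $\int\log|m|=\int f\,d\nu<0$, which is excluded.

It follows that $f_K=K^{-1}\sum_{k<K}P^kf$ tends to $\gamma(E)$ uniformly, since every limit of averaged transition probabilities is stationary. For fixed $K$, $f_K$ is jointly continuous in $(E,y,u)$. So each $E_1\in\cE$ has a $K$ and a neighbourhood in $\cE$ on which $|f_K-\gamma(E_1)|\le\delta/2$. Integrating against a stationary measure gives $|\gamma(E)-\gamma(E_1)|\le\delta/2$ there, and hence $|f_K-\gamma(E)|\le\delta$. Cover $\cE$ by finitely many such neighbourhoods and take
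$$\Psi_E=\sum_{k<K}\Big(1-\frac{k+1}K\Big)P^kf .$$
Then $f+P\Psi_E-\Psi_E=f_K$. \qed

(3.4) \emph{The function $\gamma$ is continuous, tends to $\infty$ as $|E|\to\infty$, and vanishes exactly at the critical energy, if there is one.}

\textbf{Proof.} Continuity follows from (3.3), applied to $\vp$ or $\vp^*$. If $\gamma(E)=0$, apply (2.3) to $X_n=(\xi_n,\xi_{n-1})$. We get $A(x,y)\pi_{(x,y)}=\pi_{(x',x)}$ for a.e.\ $(x',x,y)$, so $\pi_{(x',x)}$ depends only on $x$. Now use (3.2) and (3.1). Finally, if $|E|\ge\|\vp\|_\infty+2$, the cone $|u_1|\ge|u_2|$ is invariant, and
\begin{equation}
\log(|E|-\|\vp\|_\infty-1)\le\gamma(E),\ L(E,z)\le\log(|E|+\|\vp\|_\infty+1).\tag{3.5}
\end{equation}
The bounds on $L(E,z)$ hold for any bounded $\vp$. \qed

\section{Use of hyperbolic times}

In this section $|\cdot|$ is the maximum norm on $\mathbb C^2$. Let $e^s,e^u$ be the unit Oseledets vectors of $DT$ on $\{\chi>0\}$. The integral $\int_0^1|\log|s_2-\theta s_1||\,d\theta$ is bounded over unit vectors $(s_1,s_2)$. By Fubini we can therefore fix $\mathbf e=(1,\theta)$, with $0\le\theta\le1$, such that $\log|\det(\mathbf e,e^s)|$ is integrable on $\{\chi>0\}$.

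Put $D_k(z)=|DT^k(z)\mathbf e|$. Call $n\ge1$ a \emph{hyperbolic time} for $z$ if
$$D_k(z)\le\mu^{k-n}D_n(z)\qquad(0\le k\le n).$$
Let $\beta_{a,b}(z)$ be the number of $n\in(a,b]$ that are not hyperbolic times for $z$.

(4.1) \emph{For a.e.\ $z$ with $\chi(z)>\log\mu$, uniformly in $0\le j\le N$ and $0\le a<b\le N$,}
$$\beta_{a,b}(T^{-j}z)\le10\,d(z)(b-a)+o(N).$$

\textbf{Proof.} Let $w=T^{-j}z$ and $0\le k\le N$. By Oseledets' theorem, $DT^k(w)$ multiplies the lengths of $e^u(w)$ and $e^s(w)$ by $e^{\pm k\chi+o(N)}$, and the angle between these vectors is $e^{o(N)}$. By the ergodic theorem, $|\det(\mathbf e,e^s(w))|=e^{o(N)}$. Expanding $\mathbf e$ in the basis $e^u,e^s$ bounds $D_k(w)$ from above. The identity $\det(DT^k\mathbf e,DT^ke^s)=\det(\mathbf e,e^s)$ bounds it from below. We obtain
$$S_k:=\log D_k(w)-k\log\mu=k(\chi-\log\mu)+o(N).$$
The running maximum of $S_k$ obeys the same formula. It increases only at hyperbolic times, and by at most $\log(\Lambda/\mu)$ at each. So $(a,b]$ contains at least $(b-a)(\chi-\log\mu)/\log(\Lambda/\mu)-o(N)$ hyperbolic times. It remains to note that $\log(\Lambda/\mu)\ge\frac1{10}\log\lambda$. \qed

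The segments $z(t)=(t,y+\theta t)$, $0\le t<1$, partition $\T^2$, and the area element is $dt\,dy$. Fix one of them; no constant below depends on the choice. We regard functions of $z$ as functions of $t$. The lifted orbit $Z_k(t)=(x_k(t),x_{k-1}(t))$ is entire in $t$, and $D_k=|Z_k'|$ for real $t$.

If $n$ is a hyperbolic time for $t_0$, put $r_n=\lambda^{1/2}/D_n(t_0)$. Let $J_n(t_0)$ be the half-open dyadic interval containing $t_0$ with $r_n/4<|J_n(t_0)|\le r_n/2$.

(4.2) \emph{Let $n$ be a hyperbolic time for $t_0$. For complex $t$ with $|t-t_0|\le r_n$,}
$$|Z_k(t)-Z_k(t_0)|\le2\lambda^{1/2}\mu^{k-n}\qquad(0\le k\le n),$$
\emph{which is at most $2\lambda^{-2/5}$ if $k<n$. On $J=J_n(t_0)$ we have $|x_n'|=D_n(t_0)(1+O(\lambda^{-3/10}))$. Hence $x_n$ maps $J$ monotonically onto an interval of length at least $\lambda^{1/2}/5$, and the image of normalized length on $J$ under $x_n\bmod1$ has density $1+O(\lambda^{-3/10})$.}

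\textbf{Proof.} Let $\rho_k=Z_k(t)-Z_k(t_0)-(t-t_0)Z_k'(t_0)$, so that $\rho_0=0$. The linear term has size at most $\lambda^{1/2}\mu^{k-n}$. Suppose the first bound holds for all $j<k$, where $k\le n$. Taylor's formula gives
$$|\rho_{j+1}|\le\Lambda|\rho_j|+C\lambda|Z_j(t)-Z_j(t_0)|^2\qquad(j<k).$$
Since $\Lambda\le\mu^2/2$,
$$|\rho_k|\le C\lambda^2\sum_{j<k}\Lambda^{k-1-j}\mu^{2(j-n)}\le C\lambda^{1/5}\mu^{2(k-n)}.$$
This closes the induction. Cauchy's estimate for $\rho_n$ gives $|x_n'(t)-x_n'(t_0)|\le C\lambda^{-3/10}D_n(t_0)$ for $|t-t_0|\le r_n/2$. Finally $|x_n'(t_0)|=D_n(t_0)$, because $|x_{n-1}'(t_0)|\le D_{n-1}(t_0)<D_n(t_0)$. \qed

From here to the end of \S6,
\begin{equation}
0\le a<b,\qquad N=b-a,\qquad I\subset[0,1)\text{ is a dyadic interval with }|I|\ge\mu^{-a}.\tag{4.3}
\end{equation}
For $a<n\le b$, let $G_n\subset I$ be a set of points having $n$ as a hyperbolic time, and let $f_n:I\to[-B,B]$ be continuous. For $t_0\in G_n$, the interval $J=J_n(t_0)$ lies in $I$, since $r_n\le\lambda^{1/2}\mu^{-n}\le|I|$. For $t\in J$ put
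$$f_n^J(t)=\sup\{f_n(t'):t'\in J,\ |x_n(t')-x_n(t)|<\lambda^{-1/3}\}.$$

(4.4) \emph{Let $h\ge0$ and $\eta>0$. Suppose that the mean of $f_n^J$ over $J$ is at most $h$ for all such $n$ and $J$. Then, outside a subset of $I$ of measure at most $e^{-\eta^2N/(2B^2)}|I|$,}
$$\sum_{a<n\le b}f_n(t)\le(h+\eta)N+B\,\#\{n\in(a,b]:t\notin G_n\}.$$

\textbf{Proof.} Let $\cJ_n$ consist of the maximal intervals among the $J_n(t_0)$, $t_0\in G_n$. They are disjoint and cover $G_n$. Let $J\in\cJ_n$ and $J'\in\cJ_{n'}$ with $n<n'$. By (4.2), $x_n$ oscillates by more than $1$ on $J$, and by at most $4\lambda^{-2/5}<\lambda^{-1/3}$ on $J'$. So $J\not\subset J'$. The intervals being dyadic, $J'$ is contained in $J$ or disjoint from it.

Define $\tilde f_n$ on $J\in\cJ_n$ as follows. On each maximal interval of $\bigcup_{n'>n}\cJ_{n'}$ contained in $J$, replace $f_n$ by its supremum there; elsewhere leave it unchanged. Then $f_n\le\tilde f_n\le f_n^J$. Let $Y_n$ equal $\tilde f_n$ minus its mean on each $J\in\cJ_n$, and $0$ off these intervals.

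On $J\in\cJ_n$ the functions $Y_k$ with $k<n$ are constant, and by Hoeffding's lemma the mean of $e^{sY_n}$ is at most $e^{s^2B^2/2}$. Removing the factors one at a time, starting from $n=b$, gives
$$\int_Ie^{s\sum Y_n}\,dt\le e^{Ns^2B^2/2}|I|.$$
With $s=\eta/B^2$, we find $\sum Y_n\le\eta N$ outside a set of the stated measure. Finally $f_n\le Y_n+h$ on the intervals of $\cJ_n$, and $f_n\le Y_n+B$ elsewhere. \qed

\section{Deviations for H\"older potentials}

(5.1) \emph{Assume (H). Let $\cE$ be a compact set of admissible energies and $\delta>0$. There are $C_1,c,\lambda_0>0$, depending only on $\vp,\cE,\delta$, with the following property. For $\lambda>\lambda_0$, $E\in\cE$, a unit vector $u\in\R^2$ and $a,b,I$ as in (4.3),}
$$\big|\log\|M_{a,b}(E,z(t))u\|-N\gamma(E)\big|\le3\delta N+C_1(\beta_{a,b}(t)+1)$$
\emph{outside a subset of $I$ of measure at most $2e^{-cN}|I|$.}

\textbf{Proof.} Let $U_n=M_{a,n}u$, take $\Phi_E$ from (3.3), and put
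$$f_n(t)=\pm\Phi_E\big(x_n(t),x_{n-1}(t),U_{n-1}(t)\big).$$
These functions are bounded independently of $\lambda$. Their sum over $(a,b]$ telescopes to
$$\pm(\log\|U_b\|-N\gamma(E))+O(1).$$
Let $G_n$ consist of all points of $I$ for which $n$ is a hyperbolic time, and let $J=J_n(t_0)$ with $t_0\in G_n$. The projective action of $A(z)$ is Lipschitz in the direction and $\alpha$-H\"older in $z$, with constants independent of $\lambda$. As $U_a$ does not depend on $t$, (4.2) gives, for $t\in J$,
$$\operatorname{dist}_{\PP}\big(U_{n-1}(t),U_{n-1}(t_0)\big)\le\sum_{a<k<n}C^{n-k}\big(2\lambda^{1/2}\mu^{k-n}\big)^\alpha\le C'\lambda^{-2\alpha/5}.$$
Also $|x_{n-1}(t)-x_{n-1}(t_0)|\le2\lambda^{-2/5}$. By equicontinuity,
$$f_n^J(t)\le\pm\Phi_E\big(x_n(t),x_{n-1}(t_0),U_{n-1}(t_0)\big)+o(1)$$
uniformly as $\lambda\to\infty$. By the last assertion of (4.2) and by (3.3), the mean of $f_n^J$ is at most $2\delta$ for large $\lambda$. Apply (4.4) to both signs with $h=2\delta$ and $\eta=\delta$. \qed

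\section{Deviations at large coupling}

When $g$ is large compared with $\lambda^{1/2}$, the series above is no longer small, and the direction of $U_{n-1}$ need not be nearly constant on $J$. We bound its total variation instead, on average over $n$. The tools are Jensen's formula and Cartan's form of the Nevanlinna characteristic. The point is that the characteristics telescope along hyperbolic times.

(6.1) \emph{Assume (A). There are $C,\kappa,\lambda_0>0$ depending only on $v$, and $c=c(v,g)>0$, with the following property. For $\lambda>\lambda_0$, $|E|\le g(\|v\|_\infty+3)$, a unit vector $u\in\R^2$ and $a,b,I$ as in (4.3),}
$$\log\|M_{a,b}(E,z(t))u\|\ge(N-1)\log g-CN-C\big(\beta_{a,b}(t)+\lambda^{-\kappa}N\big)\log2g$$
\emph{outside a subset of $I$ of measure at most $e^{-cN}|I|$.}

\textbf{Proof.} Let $S=\operatorname{diag}(1,1/g)$ and $U_n=SM_{a,n}u/\|Su\|$. Then $\|U_a\|=1$, $\|M_{a,b}u\|\ge\|U_b\|/g$, and
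$$U_n=\tilde A(x_n)U_{n-1},\qquad\tilde A(x)=\begin{pmatrix}E-gv(x)&-g\\1/g&0\end{pmatrix}.$$
On $\mathbb C^2$ we use the norm $\|(p,q)\|_*=\max(|p+iq|,|p-iq|)$. It is Euclidean on $\R^2$, and
\begin{equation}
\frac1\pi\int_0^\pi\log|p\cos s+q\sin s|\,ds=\log\tfrac12\|(p,q)\|_* .\tag{6.2}
\end{equation}
In a fixed strip about the real axis, $\tilde A$ is holomorphic and $\|\tilde A^{\pm1}\|_*\le e^\ell$, where $\ell=\log(Cg)\le2\lambda^{1/4}$.

\emph{Telescoping.} Let $n\in(a,b]$ be a hyperbolic time for $t_0$. By (4.2), all $x_k(t)$ with $k<n$ stay in the strip when $|t-t_0|\le r_n$. So $U_{n-1}$ is holomorphic and non-zero on that disc. For $r\le r_n$, let $W_n(r)$ be the mean of $\log\|U_{n-1}\|_*$ over the circle $|t-t_0|=r$. By subharmonicity it is nondecreasing in $r$, and $|W_n(r)|\le(n-a)\ell$. Put
$$\omega_n(t_0)=W_n(r_n)-W_n(r_n/2)\ge0 .$$
If $n<n'$ are hyperbolic times for $t_0$ in $(a,b]$, then $r_{n'}\le r_n/\mu\le r_n/2$. Hence
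$$W_{n'}(r_{n'})\le W_n(r_{n'})+(n'-n)\ell\le W_n(r_n/2)+(n'-n)\ell .$$
Summing over consecutive hyperbolic times of $t_0$ in $(a,b]$ gives
\begin{equation}
\sum_n\omega_n(t_0)\le2N\ell .\tag{6.3}
\end{equation}
Let $G_n$ be the set of $t_0\in I$ for which $n$ is a hyperbolic time and $\omega_n(t_0)\le\lambda^{1/12}\ell$. By (6.3), for every $t\in I$,
\begin{equation}
\#\{n\in(a,b]:t\notin G_n\}\le\beta_{a,b}(t)+2\lambda^{-1/12}N .\tag{6.4}
\end{equation}

\emph{Variation of the direction.} Let $t_0\in G_n$, $J=J_n(t_0)$ and $U_{n-1}=(p,q)$. Let $\vartheta(t)$ be a continuous argument of the real vector $U_{n-1}(t)$ on $J$. Let $\mathcal N(s)$ count the zeros of $p\cos s+q\sin s$ in $|t-t_0|\le r_n/2$; this function vanishes identically for at most one $s\in[0,\pi)$. By Jensen's formula, $\mathcal N(s)\log2$ is at most the difference of the means of $\log|p\cos s+q\sin s|$ over the circles of radii $r_n$ and $r_n/2$. Banach's indicatrix formula and (6.2) now give
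\begin{equation}
\operatorname{Var}_J\vartheta\le\int_0^\pi\mathcal N(s)\,ds\le\frac\pi{\log2}\,\omega_n(t_0)\le C\lambda^{1/3}.\tag{6.5}
\end{equation}
Cut $J$ into cells at the points where $x_n\in\Z$. By (4.2), each cell has length at most $C\lambda^{-1/2}|J|$. Call a cell \emph{quiet} if it is not an end cell and $\vartheta$ varies by at most $\lambda^{-1/12}$ on the union of the cell and its two neighbours. By (6.5), at most $C\lambda^{5/12}$ cells are not quiet. Their total length is at most $C\lambda^{-1/12}|J|$.

\emph{One step.} Put $f_n=\log g-\log(\|U_n\|/\|U_{n-1}\|)$, so that $|f_n|\le2\ell$. In a quiet cell, let $(p_0,q_0)$ be the value of $U_{n-1}/\|U_{n-1}\|$ at some point, and set
$$F(x)=(E/g-v(x))p_0-q_0 .$$
Since $v$ is analytic and non-constant, there is $0<\kappa_0\le1$ such that $\mes\{x\in\T:|v(x)-s|<\eta\}\le C\eta^{\kappa_0}$ for all $s\in\R$ and $\eta>0$. Either $|p_0|$ is so small that $|F|\ge1/2$, or $|p_0|$ is bounded below in terms of $v$. In both cases
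$$\mes\{x\in\T:|F(x)|<\eta\}\le C\eta^{\kappa_0},\qquad\int_\T\big|\log|F|\big|\le C .$$
Let $t$ be in the cell, and let $t'\in J$ satisfy $|x_n(t')-x_n(t)|<\lambda^{-1/3}$. Then $t'$ lies in the cell or a neighbour. The first component of $U_n(t')$ gives
$$e^{-f_n(t')}\ge|F(x_n(t))|-C_2\lambda^{-1/12}.$$
So $f_n^J(t)\le\log(2/|F(x_n(t))|)$ unless $|F(x_n(t))|<2C_2\lambda^{-1/12}$. At such points, and in the cells that are not quiet, use $f_n^J\le2\ell$. As $x_n$ maps a quiet cell onto a unit interval with bounded distortion, the mean of $f_n^J$ over $J$ is at most
$$h=C+C\lambda^{-\kappa}\ell,\qquad\kappa=\kappa_0/12 .$$
Since $\sum f_n=N\log g-\log\|U_b\|$, the claim follows from (6.4) and from (4.4) with $B=2\ell$ and $\eta=1$. \qed

\section{Elimination of the energy}

Fix $\lambda$ and a H\"older function $\vp$; constants may now depend on both. Let $\cE=\{E:|E|\le\|\vp\|_\infty+2\}$, and let $\Gamma:\cE\to(0,\infty)$ be continuous. Let $0<\ve<1/10$ be such that $d\le2\ve$ on $\Omega_\ve$.

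A window $(a,b]$ is \emph{regular} for $z$ if $\beta_{a,b}(z)\le21\ve(b-a)$. It is \emph{$\tau$-typical} for $(E,z)$ if, for both standard basis vectors $e_1,e_2$,
$$\big|\log\|M_{a,b}(E,z)e_i\|-\Gamma(E)(b-a)\big|<\tau\,\Gamma(E)(b-a).$$
Assume that, for all segments of \S4, all $E\in\cE$ and all $a,b,I$ as in (4.3),
\begin{equation}
\mes\{t\in I:(a,b]\text{ is regular but not }\tfrac1{40}\text{-typical}\}\le Ce^{-c(b-a)}|I|.\tag{7.1}
\end{equation}

(7.2) \emph{Then a.e.\ $z\in\Omega_\ve$ has the following property. For every $E\in\cE$, every solution of $H_zu=Eu$ or of $H_z^+u=Eu$ with $|u_k|=O(1+|k|)$ decays exponentially as $k\to+\infty$.}

\textbf{Proof.} We use the Hilbert--Schmidt norm for matrices. For $X,Y\in SL_2(\R)$ and $U\in\R^2$,
\begin{equation}
\|YX\|\,\|U\|\le\|YU\|\,\|X\|+\|Y\|\,\|X^{-1}U\|.\tag{7.3}
\end{equation}
Indeed, for a unit vector $U$ we have $YX=(YU)(X^\top U)^\top+(YU^\perp)(X^\top U^\perp)^\top$ and $\|X^\top U^\perp\|=\|X^{-1}U\|$.

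Let $\Sigma_n(z,\rho)$ be the set of $E\in\cE$ such that
$$\|M_{0,2n}\|^2\le\rho\big(\|M_{0,n}\|^2+\|M_{n,2n}\|^2\big)\qquad\text{or}\qquad\|M_{n,2n}e_1\|^2\le\rho .$$
These are polynomial inequalities of degree at most $4n$ in $E$. So $\Sigma_n(z,\rho)$ has $O(n)$ components.

Let $Q\ge2$ bound $\|A\|$ for $E\in\cE$. Put $c_1=c/2$, and fix $0<\sigma<1/3$ with $Q^{3\sigma}<e^{c_1}$. If $|t-t'|\le2\mu^{-Kn}$, the three matrices above differ at $t$ and $t'$ by at most $CnQ^{2n}(\Lambda^{2n}\mu^{-Kn})^\alpha$, and their norms are at least $1$. So we can fix an integer $K\ge2$ such that, for large $n$,
\begin{equation}
|t-t'|\le2\mu^{-Kn}\quad\Longrightarrow\quad\Sigma_n(z(t),n^3)\subset\Sigma_n(z(t'),2n^3).\tag{7.4}
\end{equation}

Let $\mathcal W_n$ be the family of windows $(a,b]\subset(Kn,(K+3)n]$ with $\sigma n\le b-a\le3\sigma n$. Call $z$ \emph{$n$-regular} if $(0,n]$, $(n,2n]$, $(0,2n]$ and all windows of $\mathcal W_n$ are regular for $z$. Let $\mathcal B_n$ be the set of $n$-regular $z$ for which some window of $\mathcal W_n$ fails to be $\frac1{20}$-typical for some $E\in\Sigma_n(z,n^3)$. This last condition defines a compact set, so $\mathcal B_n$ is Borel. We claim that
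\begin{equation}
\sum_n\mes\mathcal B_n<\infty .\tag{7.5}
\end{equation}

Fix a segment and a large $n$. If $(0,n]$, $(n,2n]$ and $(0,2n]$ are $\frac1{40}$-typical for $(E,z)$, then $E\notin\Sigma_n(z,2n^3)$. Integrate (7.1), with $I=[0,1)$, over $E$ and use Chebyshev's inequality. Outside a set of measure $Ce^{-c_1n}$, every $n$-regular $t$ then satisfies
\begin{equation}
\mes\Sigma_n(z(t),2n^3)\le e^{-c_1n}.\tag{7.6}
\end{equation}
Divide $[0,1)$ into dyadic intervals $I$ with $\mu^{-Kn}\le|I|<2\mu^{-Kn}$. Suppose that $I$ contains a point $t_*$ satisfying (7.6), and pick one energy $E_j$ in each component of $\Sigma_n(z(t_*),2n^3)$. These $O(n)$ energies depend only on $I$. By (7.4), for every $t\in I$, each $E\in\Sigma_n(z(t),n^3)$ is within $e^{-c_1n}$ of some $E_j$. For a window of $\mathcal W_n$ we then have
$$\|M_{a,b}(E)-M_{a,b}(E_j)\|\le nQ^{3\sigma n}e^{-c_1n}=o(1).$$
Since $\Gamma$ is uniformly continuous, a window that is $\frac1{40}$-typical for $E_j$ is $\frac1{20}$-typical for $E$. Now apply (7.1) on $I$ to the $O(n)$ energies $E_j$ and the $O(n^2)$ windows of $\mathcal W_n$. This is allowed because $a\ge Kn$. It follows that
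$$\mes\{t\in I:z(t)\in\mathcal B_n\}\le Cn^3e^{-c\sigma n}|I| .$$
Summing over $I$ and integrating over the segments gives $\mes\mathcal B_n\le Ce^{-c_1n}+Cn^3e^{-c\sigma n}$, which proves (7.5).

By (7.5), the invariance of area and the Borel--Cantelli lemma, a.e.\ $z$ satisfies $T^{-n}z\notin\mathcal B_n$ for all large $n$. By (4.1), for a.e.\ $z\in\Omega_\ve$ the point $T^{-n}z$ is $n$-regular for all large $n$. Fix $z$ with both properties.

Let $u\ne0$ be a solution as in the statement, and put $U_k=(u_{k+1},u_k)$. Then $E\in\Sigma_n(T^{-n}z,n^3)$ for all large $n$. On the line, this follows from (7.3) with $X=M_{-n,0}(E,z)$, $Y=M_{0,n}(E,z)$ and $U=U_0$. On the half-line, it holds because $U_0$ is a multiple of $e_1$. Consequently, for large $n$, every window in $((K-1)n,(K+2)n]$ of length between $\sigma n$ and $3\sigma n$ is $\frac1{20}$-typical for $(E,z)$.

Given a large $k$, take $n=\lfloor k/K\rfloor$ and $l=\lceil\sigma n\rceil$. The windows $(k-l,k]$, $(k,k+l]$ and $(k-l,k+l]$ are of this kind. So (7.3) gives
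$$e^{1.9\,\Gamma(E)l}\|U_k\|\le\sqrt2\,e^{1.05\,\Gamma(E)l}\big(\|U_{k+l}\|+\|U_{k-l}\|\big)\le Ck\,e^{1.05\,\Gamma(E)l}.$$
Since $l\ge\sigma k/(2K)$, $U_k$ decays exponentially. \qed

\section{Lyapounov exponents and localization}

\emph{Reflection.} We have $RTR=T^{-1}$, so $\vp^*(T^nRz)=\vp(T^{-n}z)$. Thus the operator defined by $(\vp^*,Rz)$ is the reflection of $H_z$. Forward and backward exponents agree a.e. Hence $\chi(Rz)=\chi(z)$ a.e., and for each $E$ the exponent of $(\vp^*,Rz)$ equals $L(E,z)$ a.e. In case (A), $\vp^*=\vp\circ T^{-1}$, so the reflected operator is $H_{T^{-1}Rz}$.

\emph{Exponents in case (H).} By reflection we may assume that every energy is admissible. Given $\delta>0$, (3.5) provides a compact interval $\cE$ outside which $|L(E,z)-\gamma(E)|\le\delta$. For $E\in\cE$, apply (5.1) with $a=0$, $I=[0,1)$ and $u=e_1,e_2$. Fubini, the Borel--Cantelli lemma and (4.1) give
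$$|L(E,z)-\gamma(E)|\le3\delta+10C_1d(z)$$
for a.e.\ $z$ with $\chi(z)>\log\mu$. At the other points $d\ge1/10$, and the same bound holds after increasing $C_1$.

\emph{Exponents in case (A).} In the same way, (6.1) and (4.1) give
$$L(E,z)\ge\log g-C-C\big(10d(z)+\lambda^{-\kappa}\big)\log2g$$
for $|E|\le g(\|v\|_\infty+3)$ and a.e.\ $z$ with $\chi(z)>\log\mu$. Since $\lambda^{-\kappa}\le d\le2$, this yields $L(E,z)\ge(1-C'd(z))\log g-C'$. If $C'\ge10$, the last bound is trivial where $\chi\le\log\mu$. For larger $|E|$ it follows from (3.5).

\emph{Localization.} Suppose that (H) holds and there is no exceptional energy. Take $\Gamma=\gamma$, which is continuous and has a positive minimum $\gamma_0$ by (3.4). Apply (5.1) with $\delta=\gamma_0/400$, and then choose $\ve<1/10$ with $21\ve C_1\le\gamma_0/100$. This gives (7.1) for large $\lambda$, the short windows being absorbed in the constant. The same applies to $\vp^*$.

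In case (A), take $\Gamma=\log g$. Then (7.1) follows from (6.1) and the trivial bound $\|M_{a,b}\|\le(Cg)^N$, provided that $g$, $\lambda$ and $1/\ve$ are large in terms of $v$.

In both cases, (7.2) and its reflection show that, for a.e.\ $z\in\Omega_\ve$, the solutions in (2.4) decay exponentially at each end. The spectral measures are therefore carried by eigenvalues, and all eigenfunctions decay exponentially.

Combining these conclusions with (2.2) and (3.4), we arrive at the following statements.

\begin{proposition}
Let $\vp$ be a non-constant H\"older function on $\T^2$. For each $\delta>0$ there are $C$ and $\lambda_0$, depending on $\vp$ and $\delta$, such that for $\lambda>\lambda_0$ and every $E\in\R$,
$$|L(E,z)-\gamma(E)|\le\delta+C\,d(z)\quad\text{for a.e. }z .$$
Hence $\sup_{E\in\R}|L(E)-\gamma(E)|\to0$ as $\lambda\to\infty$. If $\vp$ has no critical energy, then
$$L(E)\ge\tfrac12\min\gamma>0\qquad\text{for all }E\in\R\text{ and all }\lambda>\lambda_0(\vp).$$
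Otherwise there is exactly one critical energy $E_0$. In that case $L(E_0)\to0$, and for each $\eta>0$ we have $L(E)\ge c(\vp,\eta)>0$ whenever $|E-E_0|\ge\eta$ and $\lambda>\lambda_0(\vp,\eta)$.
\end{proposition}

\begin{proposition}
Let $v$ be real analytic and non-constant on $\T$, and let $\vp=g\,v(x)$. There are $C$ and $\lambda_0$, depending only on $v$, such that for $\lambda>\lambda_0$, $1\le g\le\exp(\lambda^{1/4})$ and every $E\in\R$,
$$L(E,z)\ge(1-C\,d(z))\log g-C\quad\text{for a.e. }z,\qquad L(E)\ge\Big(1-\frac C{\log\lambda}\Big)\log g-C .$$
In particular, the linearized operator satisfies
$$L(E)\ge\log\lambda-C\qquad\text{for all }E\in\R .$$
On its spectrum this is sharp up to the value of $C$.
\end{proposition}

\begin{proposition}
Let $\vp$ be non-constant and H\"older with no exceptional energy, or let $\vp=g\,v(x)$ as in Proposition~2 with $g_0(v)\le g\le\exp(\lambda^{1/4})$. The second case includes the linearized operator. There are $\ve,C,\lambda_0>0$, depending only on $\vp$ in the first case and only on $v$ in the second, such that for $\lambda>\lambda_0$ both $H_z$ and $H_z^+$ are localized for a.e.\ $z\in\Omega_\ve$. Moreover,
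$$\mes\Omega_\ve\ge1-\frac C{\log\lambda}.$$
\end{proposition}

\textbf{Remarks.} The pointwise inequalities, and localization a.e.\ on $\Omega_\ve$, do not depend on \cite{O,Sl}. The preprint \cite{Sl} enters only through (2.2), to pass to $L(E)$ and to bound $\mes\Omega_\ve$.

If $\vp$ has a critical energy $E_0$, Proposition~1 shows that no positive lower bound uniform in $E$ and $\lambda$ exists. It does not decide whether $L$ has zeros in an interval that shrinks to $E_0$ as $\lambda\to\infty$. In that interval we do not improve on the almost everywhere positivity of \cite{B}.

\end{document}
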